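\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\TT{\mathbb T}
\def\l{\lambda}
\def\s{\sigma}
\def\D{\Delta}
\def\G{\Gamma}
\def\Res{\mathop{\rm Res}\nolimits}
\def\Lie{\mathop{\rm Lie}\nolimits}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\newcommand\proof{{\noindent {\em Proof}.}\hspace{2mm}}
\newcommand\qed{{\hfill $\Box$}\medskip}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title{Lattice polytopes and irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext[1]{\ MSC 14J42, 14M25, 14K30, 14D07}

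\begin{abstract}
A reflexive polytope defines a family of Calabi-Yau varieties. We show that
half of such a polytope defines a symplectic variety. More precisely, to every
four-dimensional top we attach a family of toric hypersurfaces with one fixed
boundary divisor. We prove that their intermediate jacobians, when nonzero,
compactify to an irreducible symplectic variety with a Lagrangian fibration over
a weighted projective space. The dimension, the weights and, over a reflexive
base, a lower bound for $b_2$ are found by counting lattice points. The proof
computes the Hodge bundle across the whole discriminant, and needs no description
of the singular hypersurfaces. Under one more hypothesis it applies to polytopes of
any higher even dimension. It then covers the four known types of hyperk\"ahler
manifolds and the Iliev-Manivel system of cubic fivefolds. As an application we
obtain two infinite series of irreducible symplectic varieties, with $b_2\ge 23$
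and $b_2\ge 22$, which are not deformations of moduli spaces of sheaves on K3 or
abelian surfaces.
\end{abstract}

\section{Introduction}

\subsection*{1.1 Background}

A projective variety with canonical singularities is {\it irreducible symplectic}
if its smooth locus carries a holomorphic symplectic form which generates the
algebra of reflexive forms on every finite quasi-\'etale cover. These varieties
owe their importance to the decomposition theorem, completed in Theorem 1.5 of
\cite{HP}:

\smallskip

{\bf (HP)} \ {\it A projective variety with canonical singularities and trivial
canonical sheaf has a finite quasi-\'etale cover which is a product of an abelian
variety, of Calabi-Yau varieties and of irreducible symplectic varieties.}

\smallskip

Calabi-Yau varieties can be produced in large numbers from reflexive polytopes,
by Batyrev's construction \cite{Ba2}. Irreducible symplectic varieties are much
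harder to come by. The main sources are moduli spaces of sheaves on K3 or abelian
surfaces \cite{PR2}, finite quotients, relative Prym varieties \cite{BC}, and
integrable systems of intermediate jacobians.

The last source starts with a general cubic fourfold $X$. Donagi and Markman
\cite{DM} found that the intermediate jacobians of the cubic threefolds in $X$ form
an integrable system, and Iliev and Manivel \cite{IM1} proved the same for the cubic
fivefolds containing $X$. Similar systems, attached to Fano threefolds and
fivefolds, appear in \cite{IM2, Ma1, Ma2}. The introduction of \cite{IM1} puts
forward two questions. Which families of intermediate jacobians are integrable
systems? And when does such a system extend over the singular members of the family?

The first of the two cubic systems was compactified to a manifold of type OG10 by
Laza, Sacc\`a and Voisin \cite{LSV}. The second was compactified by Liu, Liu and Xu
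\cite{LLX}, to an irreducible symplectic variety of dimension $42$ with $b_2\ge 24$,
fibered over $\PP(1^{15},2^6,3)$. They used the following theorem of Sacc\`a, see
Theorem 1 in \cite{Sac} and Theorem 3.1 in \cite{LLX}:

\smallskip

{\bf (S)} \ {\it Let $M_0$ be a smooth quasi-projective variety, with a symplectic
form that extends holomorphically to a smooth compactification. Let $M_0\ra B$ be a
morphism to a normal projective variety, with connected projective general fibers,
whose image contains all the points of codimension one. Then $M_0$ is an open subset
of a $\QQ$-factorial terminal projective symplectic variety, to which the morphism
extends.}

\smallskip

To apply {\bf (S)} one has to find the base $B$, and to show that the two-form stays
non degenerate over each of its divisors. For the cubic systems this comes down to
the study of one-nodal hypersurfaces. The condition is not automatic. For instance
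\cite{IM1} contains a second system, formed by the quadric sections of $X$, and the
exact sequence at the end of that paper shows that its Kodaira-Spencer map drops
rank along the divisor of singular quadrics.

\subsection*{1.2 Summary of the results in the paper}

We answer both questions positively for an infinite class of families, defined by a
condition on their Newton polytope.

Let $\D\subset\RR^3\times\RR_{\ge 0}$ be a four-dimensional lattice polytope, and
call the last coordinate the {\it height}. Suppose that the points of height zero
form a facet $\D_0$ with the origin in its interior, and that all the other facets
are at lattice distance one from the origin. Then $\D_0$ is reflexive. Such
polytopes are known as {\it tops} \cite{CF, BS}. Fix a general Laurent polynomial $f$
with Newton polytope $\D_0$, hence a K3 surface. Let $\Sigma$ be the set of lattice
points of $\D$ which have positive height and are not interior to a facet, and
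consider the threefolds
$$f+\sum_{a\in\Sigma}\l_ax^a=0 .$$
By their intermediate jacobians we mean those of the part of $H^3$ that vanishes on
the toric boundary. Our main result is Corollary 9, together with Proposition 10:

\smallskip

{\it Let $w_0,\ldots,w_n$ be the heights of the points of $\Sigma$, with $n\ge 1$.
The intermediate jacobians of these threefolds are the general fibers of a Lagrangian
fibration
$$M_\D\lra\PP(w_0,\ldots,w_n),$$
where $M_\D$ is a $\QQ$-factorial terminal irreducible symplectic variety of
dimension $2n$. For $f$ very general, $b_2(M_\D)$ is at least the number of lattice
points of $\D_0$ that are not interior to a two-dimensional face.}

\smallskip

The threefolds need not be Fano, and no assumption is made on their degenerations or
their monodromy. In \S 2.1 we define tops of any even dimension $\ge 4$, by a weaker
condition. Theorem 8 gives the same compactification for all those that admit what
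we call a slice, and in dimension four a slice always exists (Proposition 4).
In \S 4.1 we observe:

\smallskip

{\it The deformation types $K3^{[n]}$, $Kum_n$, OG6 and OG10, and the
$42$-dimensional variety of \cite{IM1, LLX}, all come from tops of dimension four
or six.}

\smallskip

According to the classification announced in \cite{EM}, the first four are the only
types of hyperk\"ahler manifolds with $b_2\ge 5$. In \S 4.2 we work out two series of
further examples:

\smallskip

{\it For $k\ge 4$ and $\eta\ge 0$ there are $\QQ$-factorial terminal irreducible
symplectic varieties of dimension $4k^2-6k$ with $b_2\ge 23$, and of dimension
$224+60\eta$ with $b_2\ge 22$, fibered in principally polarized abelian varieties.
None is homeomorphic to a moduli space of sheaves on a K3 surface, or to its analog
for an abelian surface}, see Theorem 11.

\smallskip

The main step of the proof is Proposition 2. It says that the obvious residues
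generate the extended Hodge bundle at {\it every} point of the parameter space,
however singular the hypersurface is there. For a top, these residues are the
derivatives of a single logarithmic form. This identifies the extended Hodge bundle
with the tangent bundle of the base. In codimension one it is also dual to the Lie
algebra of the N\'eron model, which is therefore symplectic (\S 3.2), and {\bf (S)}
applies.

Several ingredients are borrowed. The relation between residues and Hodge modules is
studied by Schnell \cite{Sc1} for sufficiently ample linear systems, and by Reichelt
and Sevenheck \cite{RS} for GKZ systems. For a single toric hypersurface it goes back
to \cite{DK, Ba1}. The use of Hodge modules to extend intermediate jacobians comes
from \cite{Sc2}. Our two-form is a variant of those in \cite{Ma1, Ma2, LSV}. The use
of {\bf (HP)} to prove irreducibility follows \cite{LLX}, but we do not need their
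hypotheses that the fibers be simple and non isotrivial. Threefolds were attached to
tops by Braun \cite{Br}, as building blocks for $G_2$-manifolds. The idea that
compact hyperk\"ahler spaces should arise in this way was suggested by string theory,
see \cite{FMW, In}.

We find no new smooth example, and we only bound $b_2$ from below. We do not know
whether slices always exist in dimension greater than four, nor do we decide when
different tops give deformation equivalent varieties.

\section{Tops and their hypersurfaces}

\subsection*{2.1 Tops}

Fix $r\ge 1$ and let $d=2r+2$. Denote by $h$ the last coordinate on $\RR^d$. Let
$\D\subset\{h\ge 0\}$ be a $d$-dimensional lattice polytope such that
$\D_0=\D\cap\{h=0\}$ is a facet. We write $\D^+$ for the set of lattice points of
$\D$ with $h>0$. For a face $\G$, we write $I_j(\G)$ for the set of lattice points in
the relative interior of $j\G$. If $m\in I_r(\D_0)$, then
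$m+\D^+\subset I_{r+1}(\D)$.

\medskip\noindent {\bf Definition.}
The polytope $\D$ is a {\it top} if there is a point $m\in I_r(\D_0)$ such that
$$I_{r+1}(\D)=m+\D^+ .$$

\begin{lemm}\label{top}
{\rm (i)} If $\D$ is a top, then $I_j(\D)$ is empty for $1\le j\le r$.

{\rm (ii)} Let $d=4$ and $m\in I_1(\D_0)$. Suppose that the lattice points of $\D$
are the integer solutions of $h\ge 0$ and of inequalities $\ell_i\ge 0$, where the
$\ell_i$ are integral affine functions with $\ell_i(m)=1$. Then $\D$ is a top.
\end{lemm}

\proof (i) Otherwise $I_r(\D)$ would contain a point. Its translates by all the
lattice points of $\D$ would lie in $I_{r+1}(\D)$, which has only $|\D^+|$ elements.

(ii) If $p\in I_2(\D)$, then $h(p-m)>0$ and $\ell_i(p-m)=2\ell_i(p/2)-1>-1$.
So $p-m\in\D^+$. \qed

In particular the polytopes of \S 1.2 are tops in the present sense.

From now on $\D$ is a top. Let $f=\sum f_ax^a$ have Newton polytope $\D_0$ and be non
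degenerate: its truncation to any face defines a smooth hypersurface, possibly
empty, in the torus $\TT=(\CC^*)^d$. Choose a subset $\Sigma\subset\D^+$ which
contains all the vertices of positive height. Let $A=\CC^\Sigma$ and
$$F=f+\sum_{a\in\Sigma}\l_ax^a, \qquad \l\in A.$$

Let $P$ be a smooth projective toric variety whose fan refines the normal fan of
$\D$. Denote by $\partial=\bigcup\partial_i$ its boundary, with $\partial_0$ the
component defined by $\D_0$. The polytope gives a nef and big line bundle $L$ on $P$,
and $F$ gives a divisor $\cY\subset P\times A$.

{\it The divisor $\cY$ meets $O\times A$ transversely, for every torus orbit
$O\subset P$.} Indeed its equation there is the truncation of $F$ to a face $\G$. If
$\G\subset\D_0$ we use that $f$ is non degenerate. If not, $\G$ has a vertex
$v\in\Sigma$, and the derivative with respect to $\l_v$ does not vanish.

So for $\l$ in a dense open subset $A^0$, the fiber $Y=Y_\l$ is smooth and transverse
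to all the orbits. Its divisor $X=Y\cap\partial_0$ has dimension $2r$ and does not
depend on $\l$. We let $Z=Y\cap\TT$ and
$$V_\l=Ker\Big(H^{d-1}(Y,\QQ)\ra\bigoplus_iH^{d-1}(Y\cap\partial_i,\QQ)\Big)
=Gr^W_{d-1}H^{d-1}_c(Z,\QQ).$$
These spaces form a variation of Hodge structure $V$ on $A^0$. There is an ample
divisor supported on $\partial$, so $V_\l$ consists of primitive classes and the cup
product is non degenerate on it. Moreover $V_\l$ is orthogonal to the images of the
Gysin maps of the $Y\cap\partial_i$, which span the kernel of the restriction to $Z$.
Hence {\it $V_\l$ injects in $H^{d-1}(Z,\QQ)$}.

\subsection*{2.2 The Hodge bundle across the discriminant}

We use Saito's theory \cite{Sa1, Sa2}, with decreasing Hodge filtrations. Recall
that the direct image of a mixed Hodge module under the projection $P\times A\ra A$ is
computed by the filtered relative de Rham complex, and that it does not increase
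weights. Morphisms of mixed Hodge modules are strict for the Hodge filtration, and a
pure Hodge module is a direct sum of modules with strict support.

The variation $V$ extends uniquely to a pure Hodge module $IC(V)$ with strict support
$A$. Let
$$\cE=F^{r+1}IC(V).$$
This is a torsion free coherent sheaf on $A$, which extends the Hodge bundle
$E=F^{r+1}V$. Denote by $\Omega$ the invariant volume form on $\TT$.

\begin{prop}\label{gen}
The only Hodge types in $V$ are $(r+1,r)$ and $(r,r+1)$. The residues
$$e_a=\Res_Y\frac{x^{m+a}\,\Omega}{F^{r+1}},\qquad a\in\D^+,$$
are sections of $\cE$, and they generate it at every point of $A$.
\end{prop}

\proof Consider the constant sheaf on $(\TT\times A)-\cY$. Extend it by the derived
direct image across $\cY$, and by zero across $\partial\times A$. We get a complex
of mixed Hodge modules $\cN$ on $P\times A$. It has weights $\le 1$, since $\cY$ is a
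smooth divisor.

Let $P_J$ denote the intersection of the $\partial_i$ for $i\in J$, with
$P_\emptyset=P$. Then $\cN$ is resolved by the direct images of the constant sheaves
on the varieties $(P_J\times A)-\cY$. As $\cY$ cuts a smooth divisor on each
$P_J\times A$, their Hodge filtrations are the filtrations by the order of the pole.
Now use the exact sequences
$$0\ra\Omega^q_P(\log\partial)(-\partial)\ra\Omega^q_P\ra
\bigoplus_{|J|=1}\Omega^q_{P_J}\ra\bigoplus_{|J|=2}\Omega^q_{P_J}\ra\cdots$$
They show that the filtered direct image of $\cN$ on $A$ is that of the relative
complex $K^\bullet$, where $K^q=\Omega^q_P(\log\partial)(-\partial)\otimes\cO(*\cY)$
and
$$F^pK^q=\Omega^q_P(\log\partial)(-\partial)\otimes\cO((q-p+1)\cY)
\ \mbox{ if } q\ge p,\qquad F^pK^q=0 \ \mbox{ if } q<p.$$

The bundle $\Omega^q_P(\log\partial)$ is trivial and $\cO(-\partial)=K_P$. For
$j\ge 1$ the line bundle $K_P\otimes L^j$ has no higher cohomology, by the
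Kawamata-Viehweg theorem, and its sections are spanned by the monomials in $I_j(\D)$.
By Lemma \ref{top}, the direct image of $F^pK^\bullet$ is therefore zero for $p>r+2$.
For $p=r+2$ it reduces to one term, in degree $d$: the free $\cO_A$-module on the
forms $x^c\Omega/F^{r+1}$, with $c\in I_{r+1}(\D)=m+\D^+$.

Let $\cM$ be the $d$-th cohomology module of the direct image of $K^\bullet$. It is a
mixed Hodge module on $A$. We have shown that $F^{r+3}\cM=0$, and that these forms
generate $F^{r+2}\cM$. Over $A^0$ the fiber of $\cM$ is the second term of the exact
sequence
$$H^d_c(\TT)\lra H^d(P-Y,\partial-Y)\stackrel{\Res}{\lra}H^{d-1}_c(Z)(-1)
\lra H^{d+1}_c(\TT).$$
The outer terms have types $(0,0)$ and $(1,1)$, so the graded piece of weight $d+1$
of this fiber is $V_\l(-1)$. On the other hand $\cM$ has weights $\le d+1+\dim A$.
Its graded piece of that weight is thus a quotient of $\cM$, and $IC(V)(-1)$ is a
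direct summand of it. The surjection $\cM\ra IC(V)(-1)$ is strict, and both claims
follow. \qed

\subsection*{2.3 Slices}

There are simple relations among the $e_a$. Let $\G$ be a facet of $\D$, let
$\ell_\G$ be the lattice distance to $\G$, and let $\xi$ be the invariant vector field
on $\TT$ defined by the linear part of $\ell_\G$. Write $\l_a=f_a$ for $a\in\D_0$.
For $g\in I_r(\G)$ we have
$$\xi\Big(\frac{x^g}{F^r}\Big)=-r\sum_a\ell_\G(a)\l_a\frac{x^{g+a}}{F^{r+1}},$$
where $a$ runs over $\Sigma$ and the lattice points of $\D_0$. The product of this
function with $\Omega$ is an exact form on $\TT-Z$. If $\ell_\G(a)\ne 0$, then $g+a$
lies in $I_{r+1}(\D)$, so that $g+a-m\in\D^+$. Since $V_\l$ injects in $H^{d-1}(Z)$,
we get
\begin{equation}\label{rel}
\sum_a\ell_\G(a)\l_a\,e_{g+a-m}=0 .
\end{equation}
For $\G=\D_0$ and $g=m$ this is the Euler relation
\begin{equation}\label{euler}
\sum_{a\in\Sigma}h(a)\l_a\,e_a=0 .
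\end{equation}
For $\G\ne\D_0$, the part of (\ref{rel}) with constant coefficients is given by the
vector
$$\rho_g=\sum_{a\in\D_0}\ell_\G(a)f_a\,[g+a-m]\ \in\ \CC^{\D^+},$$
where $[b]$ denotes the basis vector indexed by $b$. All its terms have height $h(g)$.

\medskip\noindent {\bf Definition.}
Let $|\Sigma|=n+1$. We say that $\Sigma$ is a {\it slice} for $f$ if
\begin{enumerate}
\item[(a)] the $\rho_g$ and the $[a]$, for $a\in\Sigma$, span $\CC^{\D^+}$,
\item[(b)] $\dim V_\l\ge 2n$.
\end{enumerate}

\begin{prop}\label{basis}
Let $\Sigma$ be a slice and $a\in\Sigma$. On the open set $\l_a\ne 0$, the sheaf $\cE$
is free of rank $n$, with basis the $e_b$ for $b\in\Sigma-\{a\}$.
\end{prop}

\proof By (a) and (\ref{rel}), any $e_c$ is a combination, with polynomial
coefficients, of the $e_b$ for $b\in\Sigma$ and of some $e_{c'}$ with $h(c')>h(c)$. By
descending induction on the height and Proposition \ref{gen}, the $e_b$ for
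$b\in\Sigma$ generate $\cE$. Where $\l_a\neq 0$ we can eliminate $e_a$ by
(\ref{euler}). There remain $n$ generators for a sheaf whose rank is at least $n$, by
(b). They form a basis. \qed

\begin{prop}\label{four}
Let $\D$ be a four-dimensional top. The set $\Sigma$ of the points of $\D^+$ which are
not interior to a facet is a slice for the general $f$.
\end{prop}

\proof Let $R=\D^+-\Sigma$. This is the set of interior points $g$ of the facets
$\G\ne\D_0$. Consider the square matrix of the coordinates of the $\rho_g$ that are
indexed by $R$. The coefficient $f_m$ appears only on its diagonal, where the entries
are $\ell_\G(m)f_m$, with $\ell_\G(m)>0$. So its determinant is a nonzero polynomial in
the coefficients of $f$. This proves (a).

The proof of Proposition \ref{gen}, and the degeneration of the Hodge spectral
sequence, give $\dim F^2H^3_c(Z)=|I_2(\D)|=|\D^+|$. The kernel of $H^3_c(Z)\ra V_\l$ is
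a quotient of $H^2(Y\cap\partial)$. As $Y\cap\partial$ is a surface with simple normal
crossings,
$$\dim F^2H^2(Y\cap\partial)=\sum_ip_g(Y\cap\partial_i).$$
If $\partial_i$ corresponds to a facet $\G$, then $p_g(Y\cap\partial_i)=|I_1(\G)|$, see
\cite{DK}. Otherwise $Y\cap\partial_i$ is ruled or empty, and does not contribute.

Finally $I_1(\D_0)=\{m\}$. Indeed another point $m'$ would satisfy
$m'+\D^+\subset m+\D^+$, which is impossible for a nonempty finite set. So
$\dim F^2V_\l\ge|\D^+|-|R|-1=n$, and (b) follows. \qed

\section{The symplectic compactification}

In this section $\Sigma$ is a slice, with $n\ge 1$. Let $\CC^*$ act on $A$ by
$\l_a\mapsto\tau^{h(a)}\l_a$. The quotient of $A-\{0\}$ is the weighted projective
space
$$B=\PP(w_0,\ldots,w_n),$$
where the $w_i$ are the heights of the points of $\Sigma$.

Let $\CC^*$ also act on $P$, by $x^a\mapsto\tau^{-h(a)}x^a$. This preserves $F$ and
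$x^m\Omega$, and fixes $\partial_0$ pointwise. The generic stabilizer on $A$ is a
finite group. It fixes the $e_a$ for $a\in\Sigma$, so it acts trivially on $V$. Hence
$V$ descends to a smooth dense open subset $B^0\subset B$.

The variation $V(r)$ is polarizable, of types $(1,0)$ and $(0,1)$. We fix an abelian
scheme $\pi:\cJ\ra B^0$ with $R^1\pi_*\QQ\simeq V(r)$. One can take the family of
intermediate jacobians of $V$, or any family isogenous to it.

\subsection*{3.1 The two-form}

The point $m$ lies in no proper face of $r\D$ other than $r\D_0$. So on $P-Y$ the form
$x^m\Omega/F^r$ is regular, except for a simple pole along $\partial_0$. Having a pole
of order $r$ along $Y$, it defines a class
$$\omega=\Res_Y\frac{x^m\Omega}{F^r}\ \in\ F^{r+2}H^{d-1}(Y-X,\CC).$$
Its residue $\omega_X\in F^{r+1}H^{2r}(X,\CC)$ depends only on $f$. Let
$T\subset H^{2r}(X,\QQ)$ be the smallest Hodge substructure whose complexification
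contains $\omega_X$.

\begin{prop}\label{form}
There is a morphism of mixed Hodge structures $\delta:T(r-1)\ra H^2(\cJ,\QQ)$ such that
$\delta(\omega_X)$ is the class of a two-form $\s$ with the following properties.
\begin{enumerate}
\item It extends holomorphically to any smooth compactification of $\cJ$.
\item It vanishes on the fibers of $\pi$.
\item After pulling back to $A^0$, its contraction with $\partial/\partial\l_a$
restricts on the fibers to the one-form $e_a$, up to a nonzero constant factor.
\end{enumerate}
\end{prop}

\proof Consider the residue sequence
$$H^{d-3}(X)(-1)\lra H^{d-1}(Y)\lra H^{d-1}(Y-X)\lra H^{2r}(X)(-1).$$
The image of the last map contains $\omega_X$, hence $T(-1)$. The orthogonal projection
$H^{d-1}(Y)\ra V_\l$ kills the image of the first map. So we can pull the sequence
back to $T(-1)$, push it out to $V$, and twist by $\QQ(r)$. We get an extension of
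admissible variations of mixed Hodge structure
$$0\lra V(r)\lra H\lra T(r-1)\lra 0,$$
in which $T(r-1)$ is constant of weight two. The generic stabilizer is finite and acts
trivially on both ends, so the extension descends to $B^0$. The class $\omega$ is an
invariant section of $F^2H$ lifting $\omega_X$. Differentiating under the residue gives
\begin{equation}\label{nabla}
\nabla\omega=-r\sum_{a\in\Sigma}d\l_a\otimes e_a .
\end{equation}

The connecting map $T(r-1)\ra H^1(B^0,V(r))$ is a morphism of mixed Hodge structures
\cite{Sa2}. Multiplication by two on $\cJ$ acts on $R^i\pi_*\QQ$ by $2^i$, so it splits
the Leray spectral sequence. This makes $H^1(B^0,V(r))$ a direct summand of the mixed
Hodge structure $H^2(\cJ,\QQ)$, and defines $\delta$.

The class $\delta(\omega_X)$ lies in $F^2\cap W_2$. It is therefore the class of a
holomorphic two-form $\s$ on any smooth compactification of $\cJ$. On a fiber of $\pi$
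the form $\s$ is cohomologous to zero, so it vanishes. By contraction it defines a
section $\phi$ of $\Omega^1_{B^0}\otimes E$.

Up to a nonzero constant, $\phi$ and $\nabla\omega$ are de Rham representatives of the
same class in $H^1(B^0,V\otimes\CC)$. To see that they coincide, pull them back to a
smooth curve $C\ra B^0$ on which the local monodromies are unipotent. Let $\bar C$ be
its completion, and $\bar E$ the Hodge bundle in Deligne's canonical extension. Both
forms extend to sections of $\Omega^1_{\bar C}(\log)\otimes\bar E$. This holds for
$\phi$ because $\s$ is holomorphic on a compactification, and for $\nabla\omega$
because $H$ is admissible. By \cite{Zu}, this space of sections injects in
$H^1(C,V\otimes\CC)$. So the two forms agree on every such curve, hence on $B^0$, and
the last assertion follows from (\ref{nabla}). \qed

By Proposition \ref{basis}, $\s$ is non degenerate on $\cJ$. Thus $\cJ\ra B^0$ is an
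algebraic integrable system.

\subsection*{3.2 The N\'eron model is symplectic}

We recall two facts on N\'eron models in characteristic zero. If the local monodromy
is unipotent, the identity component of the N\'eron model is semi-abelian, and its
invariant one-forms are the sections of the canonical extension $\bar E$. If $N'$ is
the N\'eron model after a finite Galois base change with group $G$, then the N\'eron
model $N$ is the $G$-fixed part of the Weil restriction of $N'$, see \cite{Ed}. In
particular
\begin{equation}\label{edix}
\Lie N=(\Lie N')^G .
\end{equation}

\begin{lemm}\label{neron}
Consider an abelian scheme over a dense open subset of a smooth variety $W$. Let
$\cE_W$ be the sheaf $F^1$ of the Hodge module with strict support $W$ that extends its
first cohomology. At each point of codimension one, $\cE_W$ is dual to the Lie algebra
of the N\'eron model.
\end{lemm}

\proof Let $u$ be a local equation of the divisor. Choose a root $s=u^{1/e}$ that makes
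the monodromy unipotent, and let $\bar E$ be the canonical extension of the Hodge
bundle on this cover. It has a basis $\varepsilon_i$ of eigenvectors for $\mu_e$. Define
$0\le k_i<e$ by the condition that $s^{-k_i}\varepsilon_i$ be invariant. By (\ref{edix}),
$\Lie N=(\bar E^*)^{\mu_e}$ has basis $s^{k_i}\varepsilon_i^*$.

By \S 3.2 of \cite{Sa1}, $\cE_W$ consists of the sections of the Hodge bundle that lie
in Deligne's lattice with residues in $(-1,0]$. So $\cE_W=(s^{1-e}\bar E)^{\mu_e}$, which
has the dual basis $s^{-k_i}\varepsilon_i$. \qed

\begin{prop}\label{nondeg}
Let $D\subset B$ be any prime divisor, and $N$ the N\'eron model of $\cJ$ at its
generic point. Then $\s^n$ generates the canonical sheaf of $N$.
\end{prop}

\proof Choose $a\in\Sigma$ such that $\l_a$ does not vanish identically on $D$. Let
$W\subset A$ be the affine space $\l_a=1$. It is a finite Galois cover, with group $G$
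say, of the open subset $\l_a\ne 0$ of $B$.

The map $\CC^*\times W\ra A$ is \'etale, and the pull-back of $V$ comes from $W$. So the
restriction of $\cE$ to $W$ is the sheaf $\cE_W$ of Lemma \ref{neron}, for the pull-back
of $\cJ$. By Propositions \ref{basis} and \ref{form}, contraction with $\s$ is an
isomorphism $TW\simeq\cE_W$ on the whole of $W$. By the lemma, its transpose is an
isomorphism $\Lie N'\simeq\Omega^1_W$ at the points above $D$, where $N'$ is the N\'eron
model over $W$.

This isomorphism is equivariant. Taking invariants and using (\ref{edix}), we find that
$\s$ induces an isomorphism
$$\Lie N\simeq(\Omega^1_W)^G=\Omega^1_B$$
at the generic point of $D$. Up to a constant, $\s^n$ is the determinant of this map,
seen as a section of $K_B\otimes\det(\Lie N)^*$. The pull-back of the latter bundle to
$N$ is the canonical sheaf. \qed

\subsection*{3.3 The main theorem}

\begin{theo}\label{main}
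Let $\D$ be a top, and $\Sigma$ a slice with $n+1\ge 2$ elements, of heights
$w_0,\ldots,w_n$. Then $\cJ$ is an open subset of a $\QQ$-factorial terminal irreducible
symplectic variety $M=M_\D$ of dimension $2n$, and $\pi$ extends to a Lagrangian
fibration $M\ra\PP(w_0,\ldots,w_n)$.
\end{theo}

\proof For a prime divisor $D\subset B$, let $N_D$ be the identity component of the
special fiber of the N\'eron model. Only finitely many $D$ do not meet $B^0$. So there is
a smooth projective compactification of $\cJ$, with a morphism to $B$, on which all the
$N_D$ appear as divisors. Let $M_0$ be the open subset where $\s^n\ne 0$. It contains
$\cJ$ and, by Proposition \ref{nondeg}, the generic point of each $N_D$. Now {\bf (S)}
provides a $\QQ$-factorial terminal symplectic variety $M\supset M_0$, projective over
$B$. We must show that it is irreducible.

Let $M'\ra M$ be a connected finite quasi-\'etale cover. We claim that $M'\ra B$ has
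connected fibers. We may suppose that the cover is Galois, and then so is the finite
part $B'\ra B$ of the Stein factorization. The cover is \'etale at the generic point of
$N_D$, and $N_D$ has multiplicity one in $\pi^*D$. So one of the divisors of $B'$ above
$D$ is unramified, and hence all of them are. By purity, $B'\ra B$ is \'etale over the
smooth locus of $B$. The smooth locus of a weighted projective space is simply
connected, so $B'=B$.

By {\bf (HP)}, any such $M'$ has a further quasi-\'etale cover
$M''=Z_1\times\cdots\times Z_k$, whose factors have positive dimension. At most one of
them is abelian, and the others are Calabi-Yau or irreducible symplectic, so they have
irregularity zero. Therefore $\s$ is a sum of symplectic forms on the factors, and the
pull-back of a very ample line bundle on $B$ is an exterior product of globally generated
line bundles. Since $M''\ra B$ has connected fibers, it is a product of fibrations
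$Z_i\ra B_i$.

The general fiber is isotropic, so each $B_i$ has positive dimension. But $B$ has Picard
number one, hence $k=1$. If $M''$ were abelian, $B$ would be abelian as well. A Calabi-Yau
variety with a symplectic form is a surface, and is then irreducible symplectic. So $M''$
is irreducible symplectic. The reflexive forms on $M'$ inject in those on $M''$, so they
are generated by $\s$. \qed

Combining this with Proposition \ref{four}, we get:

\begin{coro}\label{cor}
Let $\D$ be any four-dimensional top, and let $w_0,\ldots,w_n$ be the heights of the points
of $\D^+$ which are not interior to a facet. If $n\ge 1$ and $f$ is general, then $M_\D$
is a $\QQ$-factorial terminal irreducible symplectic variety of dimension $2n$, with a
Lagrangian fibration over $\PP(w_0,\ldots,w_n)$.
\end{coro}

\noindent {\it Remark}. Read as a fan, a top as in \S 1.2 defines a degeneration of K3
surfaces, and the heights are the multiplicities in the special fiber, see \cite{DD}. One
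dimension lower they are the marks of an affine Dynkin diagram \cite{CF, BS}. The
corollary can thus be seen as a K3 analog of Looijenga's theorem \cite{Lo}, which attaches
a weighted projective space to a root system and an elliptic curve.

\subsection*{3.4 Invariants of $M_\D$}

The space $H^2(M,\QQ)$ carries a quadratic form $q$, unique up to a rational factor, such
that
$$\int_Mx^{2n}=c\,\frac{(2n)!}{n!\,2^n}\,q(x)^n$$
for some rational number $c\ne 0$, see \cite{BL}. The class $c(M)$ of $|c|$ modulo $n$-th
powers of positive rational numbers is a topological invariant.

\begin{prop}\label{inv}
{\rm (i)} If $\cJ$ is principally polarized and the $w_i$ have no common factor, then
$c(M)=(w_0\cdots w_n)^{-1}$.

{\rm (ii)} Let $d=4$ and let $\D_0$ be reflexive, so that $X$ is birational to a K3
surface $S$. The transcendental parts of $H^2(M,\QQ)$ and $H^2(S,\QQ)$ are isomorphic
Hodge structures. For $f$ very general, $b_2(M)\ge\beta$, where $\beta$ is the number of
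lattice points of $\D_0$ that are not interior to a two-dimensional face.
\end{prop}

\proof (i) Let $\ell$ be the pull-back of the rational class $\cO_B(1)$. There is a line
bundle on $\cJ$ which restricts to twice the principal polarization. Since $M$ is
$\QQ$-factorial, some $\theta\in H^2(M,\QQ)$ restricts to the principal polarization. Then
$\int\ell^n\theta^n=n!/(w_0\cdots w_n)$. As $q(\ell)=0$, the formula above gives
$\int\ell^n\theta^n=c\,n!\,q(\ell,\theta)^n$.

(ii) Here $T$ is the transcendental part of $H^2(S,\QQ)$, so it is irreducible. Since
$\s\ne 0$, the map $\delta$ embeds it in $W_2H^2(\cJ,\QQ)$. This is a quotient of the
second cohomology of a resolution of $M$, which is spanned by $H^2(M,\QQ)$ and by divisor
classes \cite{BL}. So $T$ is a summand of $H^2(M,\QQ)$. It is the whole transcendental
part, because $h^{2,0}(M)=1$. With $\ell$ and an ample class, this gives
$b_2(M)\ge\dim T+2$.

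Now let $f$ vary. The derivatives of $\omega_X$ are residues of forms with numerator
$x^{m+a}$ and denominator $f^2$, for $a$ a lattice point of $\D_0$. As $\D_0$ is reflexive,
the points $m+a$ fill $I_2(\D_0)$. So modulo $\omega_X$, these derivatives span the
$(1,1)$-part of $Gr^W_2H^2_c$ of the affine surface $f=0$. Its dimension is
$$|I_2(\D_0)|-4-\sum_{\G\subset\D_0,\ \dim\G=2}|I_1(\G)|=\beta-4,$$
see \cite{DK, Ba1}. This is the rank of the period map. Near a very general $f$, the
periods stay in the period domain of $T$, which has dimension $\dim T-2$. Hence
$\dim T\ge\beta-2$. \qed

\section{Application: Old and new symplectic varieties}

In the examples, the height is the exponent of the variable $t$.

\subsection*{4.1 The known deformation types}

If $M_\D$ is birational to a projective hyperk\"ahler manifold, then it is smooth, see
Theorem 1 in \cite{Sac}. By Huybrechts' theorem \cite{Hu} it has the same deformation
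type. So it is enough to recognize the abelian scheme $\cJ$.

\smallskip\noindent {\bf 1}. {\it Cubic fivefolds.}
Let $F$ be a cubic form in $x_0,\ldots,x_5,t$, so that $f$ defines a cubic fourfold. Here
$r=2$ and $m=x_0\cdots x_5$. The set $I_3(\D)$ consists of the monomials of degree nine
divisible by $tm$, so $\D$ is a top. The $\rho_g$ are the polynomials
$t\,\partial f/\partial x_i$. Let $\Sigma$ consist of the $tx_ix_j$ for $i<j$, the $t^2x_i$,
and $t^3$. Condition (a) holds for the Fermat cubic, hence for the general $f$, and (b)
holds since $V_\l=H^5(Y,\QQ)$ has dimension $42$. We recover the system of \cite{IM1}, and
its compactification over $\PP(1^{15},2^6,3)$ from \cite{LLX}.

\smallskip\noindent {\bf 2}. {\it Type OG10.}
With the same $f$ and $m$, let $F=f+tl$, where $l$ is a linear form in $x_0,\ldots,x_5$.
The set $I_3(\D)$ consists of the six monomials $tx_im$. The fivefold $Y$ is the blow-up of
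$\PP^5$ along the cubic threefold $f=l=0$, so $\dim V_\l=10$ and $\Sigma=\D^+$ is a slice.
This is the system of \cite{DM}, and $M_\D$ has type OG10 by \cite{LSV}.

\smallskip\noindent {\bf 3}. {\it Type $K3^{[n]}$.}
Let $f(u,x,y)$ be the general long Weierstrass equation of an elliptic K3 surface $S$ over
the $u$-line. Let $m=uxy$ and $F=f+tm\,p(u)$, with $\deg p\le n$. The monomials
$u^ix^jy^kt^h$ of $F$ are given by
$$0\le h\le 1,\quad i,j,k\ge h,\quad 2j+3k\le 6-h,\quad i+4j+6k\le 12+(n-1)h,$$
so Lemma \ref{top} applies. The equation $F=0$ defines the blow-up of a toric threefold
along $n$ fibers of $S$, and $V(1)$ is the sum of their first cohomology groups. So we can
take $\cJ$ birational to $Sym^nS$.

\smallskip\noindent {\bf 4}. {\it Types $Kum_n$ and OG6.}
Let $g(x,y)$ and $g'(x',y')$ be general long Weierstrass equations of two elliptic curves
$C_1$ and $C_2$. Let $F=g+sg'+tp$, where $p$ is a combination of the $\alpha\alpha'$ monomials
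$$x^iy^jx'^{\,i'}y'^{\,j'},\qquad j,j'\le 1,\quad 2i+3j\le\alpha,\quad 2i'+3j'\le\alpha',$$
with non negative exponents. Here $r=2$ and $m=sxyx'y'$. The points of $I_3(\D)$ correspond
to the interior points of the Newton polytope of $gg'p$. They satisfy $i\ge 1$,
$1\le j\le 2$ and $2i+3j<6+\alpha$, and likewise for $i',j'$. So $\D$ is a top.

Take $(\alpha,\alpha')=(n+1,1)$ or $(2,2)$, and let $C\subset C_1\times C_2$ be the curve $p=0$.
Stratifying $Z$ by the vanishing of $g$, $g'$ and $p$ identifies $V(2)$ with
$H^1(C)/H^1(C_1\times C_2)$. In the first case $C$ is a union of $n+1$ copies of $C_2$. In the
second it has genus five, and its class is twice the product polarization. In both cases
$\dim V_\l=2(\alpha\alpha'-1)$, so $\Sigma=\D^+$ is a slice. Take for $\cJ$ the family of the
kernels of $Jac(C)\ra C_1\times C_2$. It is birational to the generalized Kummer variety of
dimension $2n$ in the first case, and to a manifold of type OG6 in the second, see \cite{PR1}.

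\subsection*{4.2 Two infinite series}

In the next two examples $\D$ is the polytope of all the monomials of a given bidegree in six
variables. Each variable defines a facet, and $m$ is the product of the five variables other
than $t$. So $\D$ is a top by Lemma \ref{top}, and the points interior to a facet are the
monomials that involve all the variables but one.

In both cases the general hypersurface $Y$ lies in the smooth locus of the toric variety with
these six homogeneous coordinates. Its six boundary divisors are non degenerate surfaces with
three-dimensional Newton polytopes, so they have no odd cohomology. Hence $V_\l=H^3(Y,\QQ)$.
We take for $\cJ$ the family of the principally polarized intermediate jacobians $J(Y)$.

\subsubsection*{4.2.1 Conic bundles containing a given double plane}

Let $k\ge 4$. Give $x_0,x_1,x_2$ the bidegree $(0,1)$, and $y,s,t$ the bidegrees $(1,3)$,
$(1,0)$, $(1,6-k)$. After completing the square, a general form of bidegree $(2,6)$ gives an
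equation
$$y^2=s^2f_6(x)+st\,p_k(x)+t^2q_{2k-6}(x),$$
where the indices are the degrees. This is a conic bundle over $\PP^2$, with a discriminant
curve of degree $2k$. It contains the K3 surface $y^2=f_6$.

The monomials of height one are $yt$ times a monomial of degree $k-3$, and $st$ times a
monomial of degree $k$. Among them, $h^0(\cO_{\PP^2}(k-3))$ are interior to the facet defined
by $y$, and $h^0(\cO_{\PP^2}(k-6))$ to the facet defined by $s$. There remain
$$h^0(\cO_{\PP^2}(k))-h^0(\cO_{\PP^2}(k-6))=6k-9$$
points. All the $(k-2)(2k-5)$ monomials of height two belong to $\Sigma$. So $n=2k^2-3k$,
which is indeed the dimension of the Prym variety of the discriminant. The polytope $\D_0$
has $39$ lattice points, of which $10+2+2+2$ are interior to its facets. Thus $\beta=23$.

\subsubsection*{4.2.2 Del Pezzo fibrations containing a given elliptic K3 surface}

Let $\eta\ge 0$. Give $u_0,u_1$ the bidegree $(0,1)$, and $s,t,x,y$ the bidegrees $(1,0)$,
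$(1,-\eta)$, $(2,4)$, $(3,6)$. A general form of bidegree $(6,12)$ gives an equation that can
be reduced to
$$y^2=x^3+x\sum_{j=0}^4a_j(u)\,t^js^{4-j}+\sum_{j=0}^6b_j(u)\,t^js^{6-j},$$
with $\deg a_j=8+j\eta$ and $\deg b_j=12+j\eta$. This is a fibration in del Pezzo surfaces of
degree one. It contains the K3 surface $y^2=x^3+a_0x+b_0$.

At each positive height, multiplication by $y^2/m$ is a bijection from the points interior to
the facet defined by $y$ onto the monomials divisible by $y$. In the same way, multiplication by
$x^3/m$ matches the points interior to the facet defined by $x$ with the monomials divisible by
$x^2$. The facet defined by $s$ has $\eta+1$ interior points, all of height one, and those
defined by $u_0$ and $u_1$ have none. So the weights are those of the coefficients of the
$a_j$ and $b_j$ for $j\ge 1$, with $\eta+1$ weights equal to one removed. This gives
$n=112+30\eta$. The polytope $\D_0$ has $39$ lattice points, of which $10+5+1+1$ are interior
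to its facets. Thus $\beta=22$.

\begin{theo}\label{series}
For a very general K3 surface of the relevant kind, these two families of intermediate jacobians
compactify to $\QQ$-factorial terminal irreducible symplectic varieties, with Lagrangian
fibrations
$$\begin{array}{rcll}
M_k & \lra & \PP(1^{6k-9},2^{(k-2)(2k-5)}), & k\ge 4,\\[1mm]
M'_\eta & \lra & \PP(1^{21+\eta},2^{22+4\eta},3^{22+6\eta},4^{22+8\eta},5^{13+5\eta},6^{13+6\eta}),
\quad & \eta\ge 0.
\end{array}$$
They have dimensions $4k^2-6k$ and $224+60\eta$, and $b_2(M_k)\ge 23$, $b_2(M'_\eta)\ge 22$. None
of them is homeomorphic to a moduli space of semistable sheaves, for a generic polarization, on
a K3 surface, or to the Albanese fiber of such a moduli space on an abelian surface.
\end{theo}

\proof By Corollary \ref{cor}, Proposition \ref{inv} and the counts above, only the last
assertion remains. In the abelian case these spaces have $b_2\le 8$, and in the K3 case they have
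$c=1$, see \cite{PR2}. By Proposition \ref{inv} it is therefore enough to check that the product
of the weights is not an $n$-th power. For $M_k$ its $2$-adic valuation is $(k-2)(2k-5)$, which
lies strictly between $0$ and $n=2k^2-3k$. For $M'_\eta$ its $5$-adic valuation is $13+5\eta$,
which lies strictly between $0$ and $n=112+30\eta$. \qed

\noindent {\it Remark}. The equations of \S 4.2.2 are those used in \cite{FMW} to describe
$E_8$-bundles on elliptic surfaces, so $M'_\eta$ should be related to the moduli of such bundles.
We have not used or proved this relation.

\end{document}
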